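# Large global solutions of the two-dimensional compressible Navier–Stokes equations with no-slip boundary and large bulk viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the barotropic compressible Navier–Stokes equations in any smooth bounded planar domain, with the no-slip condition, have a unique global strong solution for arbitrarily large data if the bulk viscosity is large. Interior vacuum is allowed. The initial density must be positive and Hölder continuous at the wall, and the viscosity threshold depends only logarithmically on its Hölder constant. We also show that no density bound is possible without regularity at the wall. Thus the density bound known for periodic and slip conditions is false, as it stands, for the no-slip problem.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded connected domain with smooth boundary. We consider

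$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho\dot u+\nabla P=Lu,\qquad u|_{\partial\Omega}=0,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0). \tag{1.1}
$$

Here $\dot u=u_t+u\cdot\nabla u$, $P=a\rho^\gamma$ with $a>0$ and $\gamma>1$, and $L=\Delta+(\nu-1)\nabla\operatorname{div}$. We have rescaled so that the shear viscosity and the mean density equal $1$. In physical variables, $\nu=(2\mu+\lambda)/\mu\ge1$.

### Previous results

**Large bulk viscosity.** Danchin and Mucha constructed global large solutions for large $\nu$ on $\mathbb R^2$ and, for merely bounded densities, on $\mathbb T^2$ [1]. Wang, Wu and Zhong treated magnetohydrodynamics on $\mathbb R^2$ [2] and convex domains with a slip condition [3]. Lei and Xiong [4] obtained strong solutions with slip conditions and removed the restriction on $\operatorname{div}u_0$. The no-slip case is posed as an open problem in [3].

**Density-dependent bulk viscosity.** For $\lambda=\rho^\beta$, large strong solutions were obtained for $\beta>3$ by Vaigant and Kazhikhov, for $\beta>4/3$ in [5], and recently for $\beta>1$ [6] and $\beta=1$ [7]. These results concern domains without boundary or slip conditions. The no-slip results, such as [8], need rotational symmetry.

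**No-slip without symmetry.** For large data there are the weak solutions of Lions and Feireisl [9], which are not known to have bounded density. To my knowledge, all more regular global solutions require smallness:

- Matsumura and Nishida [10] assume small $H^3$ perturbations of equilibrium.
- Perepelitsa [11] assumes data near equilibrium in a half-space and a large viscosity ratio.
- Fan and Li [12] assume small energy in three dimensions, with density positive and $H^2$ near the wall.
- Wang and Zhong [13] assume small energy in a half-plane and allow unbounded density.

### New results

Fix $M\ge1$ and $\alpha\in(0,1)$. We assume that $u_0\in H_0^1$, that $\rho_0$ is measurable on $\overline\Omega$ with mean $1$, and that for some $K\ge1$,

$$
\begin{gathered}
0\le\rho_0\le M,\qquad \|\nabla u_0\|_2\le M,\\
\rho_0(y)\ge 1/M,\qquad |\rho_0(x)-\rho_0(y)|\le K|x-y|^\alpha\qquad(x\in\overline\Omega,\ y\in\partial\Omega).
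\end{gathered}\tag{H}
$$

Inside $\Omega$ the density may vanish or be discontinuous.

The data are called *regular* if $\rho_0\in W^{1,q}$ for some $2<q<\infty$, $u_0\in H^2\cap H^1_0$, and $Lu_0-\nabla P(\rho_0)\in\sqrt{\rho_0}\,L^2$. A *strong solution* satisfies, on compact time intervals,

$$
\rho\in C_tW^{1,q},\quad u\in C_tH^2\cap L^2_tW^{2,q},\quad u_t\in L^2_tH_0^1,\quad\sqrt\rho\,u_t\in L^\infty_tL^2 .
$$

Write $\sigma(t)=\min\{1,t\}$.

**Theorem 1.** There are $\nu_0$ and $C$, depending only on $\Omega,a,\gamma,M,\alpha$, with the following property. If (H) holds and

$$\nu\ge\max\{\nu_0,(\log K)^{3/2}\},$$

then (1.1) has a global finite-energy weak solution such that

$$
0\le\rho\le2M,\qquad \|\rho-1\|_2^2+\sigma\|\nabla u\|_2^2\le Ce^{-9at/(10\nu)},\qquad\int_0^\infty\sigma\|Lu-\nabla P\|_2^2\,dt\le C. \tag{1.2}
$$

If the data are regular and $\alpha\le1-2/q$, then the unique local strong solution is global and satisfies (1.2).

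All regular data with $\rho_0\geq 0$ in $\Omega$ and $\rho_0>0$ on $\partial\Omega$ satisfy (H) for some $M$ and $K$, with $\alpha=1-2/q$. No smallness of $\operatorname{div}u_0$ is required.

**Corollary 2 (incompressible limit).** Let $\nu\to\infty$. Let $(\rho_0^\nu,u_0)$ satisfy (H) with fixed $M,\alpha$ and $\log K_\nu\le\nu^{2/3}$, and let $\rho_0^\nu\to\rho_0$ in $L^1$. Along a subsequence, the solutions of Theorem 1 satisfy $\rho^\nu(t)\to\varrho(t)$ in $L^2$ for every $t$, and $\sqrt{\rho^\nu}u^\nu\to\sqrt\varrho\, U$ in $L^2((0,T)\times\Omega)$ for every $T$. The limit has $U\in L^2(0,\infty;H^1_0)$ and is a weak solution of

$$
\varrho_t+\operatorname{div}(\varrho U)=0,\qquad(\varrho U)_t+\operatorname{div}(\varrho U\otimes U)+\nabla\Pi=\Delta U,\qquad\operatorname{div}U=0 .
$$

Its initial density is $\rho_0$, and its initial momentum, tested against solenoidal fields, is $\rho_0u_0$.

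Every bounded $\rho_0\ge0$ of mean $1$ is such a limit: replace it by $1$ in a wall layer of width $e^{-\sqrt\nu}$ and normalize the mass.

In [1–4] the density bound requires no regularity of $\rho_0$. With no-slip this fails, even for small data.

**Theorem 3 (norm inflation).** Let $\Omega$ be symmetric under $x_1\mapsto-x_1$ and coincide with $\{x_2>0\}$ in $\{|x|<8\}$. Fix any $\nu\ge1$, $\varepsilon\in(0,\frac12)$, $R>2$ and $T_0\in(0,1)$. There is a smooth $\rho_0$ of mean $1$, with $\|\rho_0-1\|_\infty\le\varepsilon$, such that the strong solution with $u_0=0$ has $\|\rho(t)\|_\infty>R$ at some time $t\le T_0$ in its lifespan.

So the dependence on $K$ in Theorem 1 cannot be removed. We do not treat, at fixed $\nu$, vacuum that initially touches the wall.

### Method

We use the key idea of [2], which goes back to [1, 14, 15]. The energy estimates are made uniform in $\nu$. Along particle paths the pressure then damps the density, while the effective viscous flux acts with a factor $1/\nu$.

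With no-slip the flux has an additional harmonic part, which is a singular integral of the pressure. We bound it by a Dini integral centred at wall points, and we propagate this integral using the fact that wall points do not move.

The main difficulty is to keep the vacuum away from the wall. On the time scale $t/\nu$, its area shrinks at rate almost $a$, so the associated length shrinks at rate almost $a/2$. An explicit kernel computation shows that it can approach the wall at rate at most about $\frac{3\sqrt3}{4\pi}a$. The proof closes because $\frac{3\sqrt3}{4\pi}<\frac12$.

The velocity splitting below is taken from [11, 16]. A related one-sided Hölder seminorm appears in [12]. The Jacobian estimate is used as in [5]. The proof of Theorem 3 is in the spirit of [17].

## 2. Preliminaries

Write $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\Omega_r(y)=\Omega\cap\{|z-y|<r\}$. Let $\bar f$ be the mean of $f$ and $[f]_\alpha$ its Hölder seminorm on $\overline\Omega$. We set $\operatorname{curl}U=\partial_1U_2-\partial_2U_1$ and $\nabla^\perp=(-\partial_2,\partial_1)$, so that $\Delta=\nabla\operatorname{div}+\nabla^\perp\operatorname{curl}$.

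Until Section 7, $\nu$ is large, and constants depend only on $\Omega,a,\gamma,M,\alpha$. We use the following known facts.

**(F1)** Regular data have a unique local strong solution. If its maximal time $T^*$ is finite, then $\limsup_{t\uparrow T^*}\|\rho(t)\|_\infty=\infty$ [16].

**(F2)** For $1<p<\infty$ and $k=1,2$, the Dirichlet–Stokes problem with prescribed mean-zero divergence is uniquely solvable. For $U|_{\partial\Omega}=0$ and $\bar\pi=0$,

$$\|U\|_{W^{k,p}}+\|\pi\|_{W^{k-1,p}}\le C_p\big(\|\Delta U-\nabla\pi\|_{W^{k-2,p}}+\|\operatorname{div}U\|_{W^{k-1,p}}\big).$$

See [18, Ch. IV].

**(F3)** Let $U\in H_0^1$, $y\in\partial\Omega$ and $r\le\operatorname{diam}\Omega$. If $\Delta U=\nabla\pi$ and $\operatorname{div}U$ is constant in $\Omega_r(y)$, then

$$\sup_{\Omega_{r/2}(y)}\big(|\nabla U|+r|\nabla^2U|\big)\le Cr^{-1}(\|\nabla U\|_2+\|\pi\|_2).$$

This is local boundary regularity [18, Ch. IV], rescaled. For fixed $\nu$, the analogues of (F2) and (F3) hold for the strongly elliptic operator $L$, with constants depending on $\nu$.

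**(F4)** For $f\in H^1$ and $v\in H_0^1$, we have $|\int f\det\nabla v|\le C\|f\|_{H^1}\|\nabla v\|_2^2$. This follows from [19] after extension to $\mathbb R^2$.

**(F5)** Fix $\nu$. A sequence of solutions with uniformly bounded densities and energies, and with initial data converging in $L^2$, has a subsequence converging to a finite-energy weak solution. The densities converge strongly and the velocities converge weakly in $L^2_tH^1_0$ [9].

For a strong solution, split $u=v+w$, where $v$ and $w$ vanish on $\partial\Omega$ and

$$Lv=\rho\dot u,\qquad Lw=\nabla P .$$

Define

$$Q=P-\bar P,\qquad F=\nu\operatorname{div}v,\qquad g=\nu\operatorname{div}w,\qquad h=g-Q .$$

The effective viscous flux is $F+h$. The flow of $u$ is a homeomorphism of $\overline\Omega$ that fixes every wall point. Along each particle path, either $\rho\equiv0$ or

$$\nu\frac{d}{dt}\log\rho=\bar P-P-h-F. \tag{2.1}$$

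Apply (F2) to $v$ with $\pi=-(\nu-1)\operatorname{div}v$, and to $w$ with $\pi=Q-(\nu-1)\operatorname{div}w$. For large $\nu$ the divergence terms can be absorbed. For $p\in\{2,36/17,4\}$ this gives

$$\|v\|_{W^{2,p}}+\|F\|_{W^{1,p}}\le C\|\rho\dot u\|_p,\qquad\|w\|_{W^{1,p}}+\|h\|_p\le C\nu^{-1}\|Q\|_p. \tag{2.2}$$

We may assume $\alpha\le1/18$, at the cost of replacing $K$ by $CK$. We will only use $K\le C\exp(\nu^{2/3})$. By Sobolev embedding,

$$\|\nabla v\|_\infty+\|F\|_\infty+[F]_\alpha\le C\Lambda,\qquad\Lambda(t):=\|\rho\dot u\|_{36/17}. \tag{2.3}$$

## 3. Two estimates at the wall

In this section $g\in C^\alpha(\overline\Omega)$ is any function of mean zero, and

$$\Delta W=\nabla\pi,\qquad\operatorname{div}W=g,\qquad W|_{\partial\Omega}=0,\qquad\bar\pi=0. \tag{3.1}$$

Put $H=\pi-g$ and $\omega=\operatorname{curl}W$. Then $\nabla H=\nabla^\perp\omega$, so $H$ and $\omega$ are harmonic. Define

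$$
m_g(r)=\sup_{y\in\partial\Omega}r^{-1/2}\|g-g(y)\|_{L^4(\Omega_r(y))},\qquad
\mathcal D(g)=\int_0^\infty m_g(r)\frac{dr}r,\qquad
\langle g\rangle=\sup_{r>0}\frac{m_g(r)}{r^{\alpha}} .
$$

Both $\mathcal D$ and $\langle\cdot\rangle$ are seminorms bounded by $C[\cdot]_\alpha$. Direct integration shows that

$$m_g(r)\le\eta\min\{Yr^\alpha,1,r^{-1/2}\}\ \text{ for all }r\quad\Longrightarrow\quad\mathcal D(g)\le C\eta\log(e+Y). \tag{3.2}$$

**Lemma 4.** We have $|W(x)|\le C\,d(x)\,\mathcal D(g)$, $\|H\|_\infty\le C\mathcal D(g)$ and $[H]_\alpha\le C\langle g\rangle$.

*Proof.* Fix $x$, put $d=d(x)$, and let $y$ be a nearest wall point. Let $r_j=2^{j+2}d$. Write $g-g(y)$ as a finite sum $\sum_{j\ge0}g_j$, where $g_0$ is its restriction to $\Omega_{r_0}(y)$ and $g_j$ is its restriction to $\Omega_{r_j}(y)\setminus\Omega_{r_{j-1}}(y)$.

Let $(W_j,\pi_j)$ solve (3.1) with divergence $g_j-\bar g_j$. Then $W=\sum W_j$, and (F2) gives

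$$\|\nabla W_j\|_2+\|\pi_j\|_2\le Cr_jm_g(r_j),\qquad\|\nabla W_0\|_4\le Cr_0^{1/2}m_g(r_0).$$

It follows that

$$|W_j(x)|\le Cd\,m_g(r_j),\qquad|\nabla\operatorname{curl}W_j(x)|\le Cr_j^{-1}m_g(r_j).$$

For $j\ge1$ this is (F3) in $\Omega_{r_{j-1}}(y)$, together with $W_j(y)=0$. For $j=0$ use Morrey's inequality and the interior estimate for the harmonic function $\operatorname{curl}W_0$.

Since $r^{1/2}m_g(r)$ is nondecreasing, summing over $j$ gives

$$|W(x)|\le Cd\int_d^\infty m_g(r)\frac{dr}r,\qquad|\nabla H(x)|\le C\int_d^\infty m_g(r)\frac{dr}{r^2}.$$

Outside a fixed collar of the wall, $|H|\le C\|H\|_2\le C\|g\|_2\le C\mathcal D(g)$. Integrating the gradient bound along normals extends this estimate to the collar. Finally, $|\nabla H|\le C\langle g\rangle d^{\alpha-1}$, which in a smooth domain implies the Hölder bound. ∎

The normal component of $W$ satisfies a better estimate.

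**Lemma 5.** There are $d_0>0$ and $C$, depending only on $\Omega$, with the following property. Let $d=d(x)\le d_0$. Suppose $g=g_1+g_2$ with $g_1,g_2$ bounded, $g_2\le0$, and $g_2(z)=0$ whenever $d(z)<d$. Then

$$
\frac{W(x)\cdot\nabla d(x)}{d}\ge-\min\Big\{\frac5{12}\|g_2\|_\infty,\ Cd^{-1/2}\|g_2\|_4\Big\}-C\|g_1\|_\infty-C\|g\|_2 .
$$

In particular, taking $g_2=0$ and using $\pm g$, we have $|W\cdot\nabla d|\le Cd\|g\|_\infty$ on $\{d\le d_0\}$.

*Proof.* Choose coordinates in which the nearest wall point is $0$ and $x=(0,d)$. Put $x^*=(0,-d)$. For small $d_0$, the exterior ball condition gives $|z-x^*|\ge d$ on $\Omega$.

*Step 1: a representation formula.* Extend $W$ by zero. The Biot–Savart formula gives

$$f(s):=W_2(0,s)=\frac1{2\pi}\int_\Omega\frac{(s-z_2)g(z)-z_1\omega(z)}{z_1^2+(z_2-s)^2}\,dz .$$

Since $f$ vanishes near $s=-d$, we have $W_2(x)=f(d)-f(-d)-2df'(-d)$. Therefore

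$$W_2(x)=\frac1{2\pi d}\int_\Omega k(z/d)\,g(z)\,dz-\frac1{4\pi}\int_\Omega\omega\,\Delta\psi\,dz, \tag{3.3}$$

where

$$k(\zeta)=p_\zeta(1)-p_\zeta(-1)-2p_\zeta'(-1),\qquad p_\zeta(s)=\frac{s-\zeta_2}{\zeta_1^2+(\zeta_2-s)^2},$$

$$\psi(z)=z_1\Big(\log\frac{|z-x|}{|z-x^*|}+\frac{2dz_2}{|z-x^*|^2}\Big).$$

To identify the second term we used

$$\tfrac12\Delta\psi=\frac{z_1}{|z-x|^2}-\frac{z_1}{|z-x^*|^2}+2d\,\partial_2\frac{z_1}{|z-x^*|^2}.$$

*Step 2: the vorticity term.* On $\partial\Omega$ we have $|z_2|\le C|z|^2$ and $|\partial_Tz_2|\le C|z|$, where $\partial_T$ is the tangential derivative. Hence $|z-x^*|$ is comparable to $|z|+d$ there, and $\vartheta=4dz_2/|z-x^*|^2$ satisfies $|\vartheta|\le\frac12$ for small $d_0$. We can write

$$\psi=\tfrac12z_1\big(\log(1-\vartheta)+\vartheta\big)=d^2z_2^2\,\Psi,\qquad|\nabla^j\Psi|\le C(|z|+d)^{-3-j}\ \text{ on }\partial\Omega\quad(j\le2).$$

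Thus, on $\partial\Omega$,

$$|\psi|+|\nabla\psi|\le\frac{Cd^2}{|z|+d},\qquad|\partial_T\nabla\psi|\le\frac{Cd^2}{(|z|+d)^2}.$$

The $L^2(\partial\Omega)$ norms of these quantities are $O(d^{3/2})$ and $O(d^{1/2})$. By interpolation, $(\psi,\partial_n\psi)$ has norm $O(d)$ in $H^{3/2}(\partial\Omega)\times H^{1/2}(\partial\Omega)$.

Choose $\tilde\psi$ with the same two traces and $\|\tilde\psi\|_{H^2}\le Cd$. Then $\psi-\tilde\psi\in W_0^{2,4/3}(\Omega)$. Since $\omega\in L^4$ is harmonic,

$$\Big|\int\omega\Delta\psi\Big|=\Big|\int\omega\Delta\tilde\psi\Big|\le Cd\|\omega\|_2\le Cd\|g\|_2 .$$

*Step 3: the main term.* On $\{|\zeta+e_2|\ge1\}$ we have $|k(\zeta)|\le C|\zeta-e_2|^{-1}(1+|\zeta|)^{-2}$, by Taylor's formula for large $\zeta$. So $k\in L^1\cap L^{4/3}$ on this set. The contributions of $g_1$ and $g_2$ to (3.3) are therefore at most $Cd\|g_1\|_\infty$ and $Cd^{1/2}\|g_2\|_4$ in absolute value.

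It remains to obtain the constant $5/12$. The exterior ball gives $d(z)\le z_2+C|z|^2$. So the contribution of $g_2$ is at least

$$-\frac{d\,\|g_2\|_\infty}{2\pi}\int_{E_d}k_+\,d\zeta,\qquad E_d=\{\zeta_2+Cd|\zeta|^2\ge1,\ |\zeta+e_2|\ge1\}.$$

As $d\downarrow0$, the sets $E_d$ decrease to $\{\zeta_2\ge1\}$. For $\zeta_2>1$,

$$k(\zeta)=\int_{-1}^1(1-s)\,p_\zeta''(s)\,ds,\qquad p_\zeta''(s)=\partial_{\zeta_1}^2\frac{\eta}{\zeta_1^2+\eta^2},\qquad\eta=\zeta_2-s>0,$$

where the second identity uses harmonicity.

As $\zeta_1$ runs through $\mathbb R$, the function $\partial_{\zeta_1}\frac{\eta}{\zeta_1^2+\eta^2}$ rises from $0$ to $\frac{3\sqrt3}{8\eta^2}$, falls to the opposite value, and rises back to $0$. Hence $\int(p_\zeta'')_+\,d\zeta_1=\frac{3\sqrt3}{4\eta^2}$, and

$$\frac1{2\pi}\int_{\zeta_2>1}k_+\le\frac1{2\pi}\int_{-1}^1(1-s)\frac{3\sqrt3}{4(1-s)}\,ds=\frac{3\sqrt3}{4\pi}<\frac5{12}.$$

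Dominated convergence now fixes $d_0$. ∎

For the function $g$ of Section 2, the solution of (3.1) is $W=\nu w$, and $H=-\nu h$. Lemma 4 gives $[h]_\alpha\le C\nu^{-1}(\langle Q\rangle+[h]_\alpha)$, and the last term can be absorbed. Thus

$$
|w|\le C\nu^{-1}d\,\mathcal D(g),\qquad\|h\|_\infty\le C\nu^{-1}\mathcal D(g),\qquad\nu[h]_\alpha+\langle g\rangle\le C\langle Q\rangle. \tag{3.4}
$$

## 4. Energy estimates

Put $\tau=t/\nu$ and $b=9a/10$. Define

$$\mathcal A(U)=\|\nabla U\|_2^2+(\nu-1)\|\operatorname{div}U\|_2^2,\qquad A^2=\mathcal A(v),\qquad B=\|\sqrt\rho\,\dot u\|_2,\qquad S=\|\rho-1\|_2 .$$

**Proposition 6.** If a strong solution with data (H) has $\rho\le2M$ on $[0,T]$ and $\nu$ is large, then

$$S^2+\sigma A^2\le Ce^{-b\tau},\qquad\int_0^T\sigma e^{b\tau}B^2\,dt\le C,\qquad\int_0^Te^{b\tau/8}\Lambda\,dt\le C\nu^{2/3}. \tag{4.1}$$

*Proof.* The energy identity gives $\int_0^T\mathcal A(u)\,dt\le C$. By (2.2),

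$$A\le CB,\qquad A^2\le2\mathcal A(u)+C\nu^{-1},\qquad\|\nabla u\|_2\le A+C\nu^{-1}S,\qquad A(0)^2\le C\nu. \tag{4.2}$$

*Step 1: the gradient.* We have

$$B^2=\int Lv\cdot\dot u=-\tfrac12(A^2)'+\int Lv\cdot\big(w_t+w\cdot\nabla v+u\cdot\nabla w+v\cdot\nabla v\big).$$

Since $P_t=-\operatorname{div}(Pu)-(\gamma-1)P\operatorname{div}u$,

$$\int Lv\cdot w_t=-\int P_t\operatorname{div}v=\frac1\nu\int\big((\gamma-1)PF\operatorname{div}u-Pu\cdot\nabla F\big)\le C\nu^{-1}B\|\nabla u\|_2 .$$

The next two terms are at most $C\nu^{-1}B(A+\|\nabla u\|_2)$, because $\|w\|_{W^{1,4}}\le C/\nu$. For the last term, integration by parts gives

$$\int Lv\cdot(v\cdot\nabla v)\le C\|\nabla v\|_3^3+(\nu-1)\int\operatorname{div}v\,\big(2\det\nabla v-\tfrac12(\operatorname{div}v)^2\big)\le CA^2B.$$

Here we used (F4), (2.2) and $\|f\|_3^3\le C\|f\|_2^2\|f\|_{H^1}$. Therefore

$$(A^2)'+B^2\le CA^4+C\nu^{-2}A^2+C\nu^{-4}S^2. \tag{4.3}$$

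*Step 2: the density.* Let $\mathcal H=\int(\rho\log\rho-\rho+1)$, so that $cS^2\le\mathcal H\le S^2$. We have $\int(\rho-1)=0$ and $(\rho-1)(P-a)\ge a(\rho-1)^2$. With (2.2) this yields

$$\mathcal H'=-\frac1\nu\int(\rho-1)(P-a+h+F)\le-\frac{19a}{20\nu}S^2+\frac C\nu B^2 .$$

By (4.2), $A^4\le2\mathcal A(u)A^2+C\nu^{-1}B^2$. So for large $\nu$, the quantity $E=A^2+\mathcal H$ satisfies

$$E'+b\nu^{-1}E+\tfrac12B^2\le C\mathcal A(u)E .$$

Also $E(0)\le C\nu$ and $\int_0^{\sigma(T)}E\,dt\le C$. Gronwall's inequality, without and with the weight $\sigma$, gives

$$\int_0^Te^{b\tau}B^2\,dt\le C\nu,\qquad\sup_{[0,T]}\sigma e^{b\tau}E+\int_0^T\sigma e^{b\tau}B^2\,dt\le C. \tag{4.4}$$

Since $S\le C$, the first two claims follow.

*Step 3: the acceleration.* A crude form of Hoff's estimate [15] suffices. Write the momentum equation as $\rho\dot u_i=\partial_j\mathbb T_{ij}$, where $\mathbb T=\nabla u+((\nu-1)\operatorname{div}u-P)I$. Applying $\partial_t+\operatorname{div}(u\,\cdot)$ gives

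$$\rho(\partial_t+u\cdot\nabla)\dot u_i=\partial_j\big(\dot{\mathbb T}_{ij}+\mathbb T_{ij}\operatorname{div}u-\mathbb T_{ik}\partial_ku_j\big)=(L\dot u)_i+\partial_j\mathcal R_{ij},$$

with $|\mathcal R|\le C(\nu|\nabla u|^2+|\nabla u|)$. Since $\dot u=0$ on the wall, testing with $\dot u$ gives

$$(B^2)'+\|\nabla\dot u\|_2^2\le C\nu^2\|\nabla u\|_4^4+C\|\nabla u\|_2^2\le C\big(\nu^2A^2B^2+B^2+\nu^{-2}S^2\big). \tag{4.5}$$

Multiply by $\sigma e^{b\tau/2}$ and use (4.4). This gives $\int_0^T\sigma e^{b\tau/2}\|\nabla\dot u\|_2^2\,dt\le C\nu^3$.

Interpolation between $L^2$ and $L^4$ gives $\Lambda\le CB^{8/9}\|\nabla\dot u\|_2^{1/9}$. Hence, on any time interval $I$,

$$
\int_Ie^{b\tau/8}\Lambda\le C\Big(\int_Ie^{b\tau/2}B^2\Big)^{4/9}\Big(\int_I\sigma e^{b\tau/2}\|\nabla\dot u\|_2^2\Big)^{1/18}\Big(\int_I\sigma^{-1/9}e^{-b\tau/4}\Big)^{1/2}. \tag{4.6}
$$

The right side is $O(\nu^{4/9+1/6})$ on $\{t\le1\}$ and $O(\nu^{1/6+1/2})$ on $\{t\ge1\}$. ∎

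## 5. Proof of Theorem 1 for regular data

Fix $\kappa=\min\{b/8,\ \frac12a\gamma(4M)^{-\gamma}\}$. Then

$$P(\rho_1)-P(\rho_2)\ge2\kappa(\log\rho_1-\log\rho_2)\qquad\text{for }\rho_1\ge\rho_2\ge\frac1{4M}. \tag{5.1}$$

Put $N=\nu^{3/4}$ and $\phi(t)=\min\{1,e^{-\kappa(\tau-N)}\}$. Assume that on $[0,T]$,

$$\rho\le2M,\qquad\mathcal D(g(t))\le\nu^{7/8}\phi(t). \tag{5.2}$$

We shall improve these bounds to $\rho\le\frac32M$ and $\mathcal D(g)\le CN\phi$, with $C$ independent of $T$ and $\nu$.

Both $\|\rho\|_\infty$ and $\mathcal D(g)$ are continuous in time, because $\rho,g\in C_tW^{1,q}$. Both inequalities in (5.2) are strict at $t=0$. Indeed, (H), (3.2) and (3.4) give, at $t=0$,

$$\mathcal D(g)\le C(1+\|g\|_\infty)\log(e+K)\le C\nu^{2/3}\big(1+\nu^{-1}\mathcal D(g)\big),$$

so $\mathcal D(g(0))\le C\nu^{2/3}$.

From (5.2), (3.4) and (2.3),

$$\|h\|_\infty\le C\nu^{-1/8}\phi,\qquad|u|\le C(\Lambda+\nu^{-1/8}\phi)\,d. \tag{5.3}$$

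We also have $e^{-\kappa\tau}\le\phi$ and $\nu^{-1}\int_0^\infty\phi\,dt\le CN$. By the definition of $\phi$ and (4.1),

$$
\frac1\nu\int_0^te^{-2\kappa(t-s)/\nu}\phi(s)\,ds\le C\phi(t),\qquad\frac1\nu\int_0^te^{-2\kappa(t-s)/\nu}\Lambda(s)\,ds\le C\nu^{-1/3}e^{-\kappa\tau}. \tag{5.4}
$$

Let $Z(t)$ be the image under the flow of the compact set $\{\rho_0\le1/(2M)\}$. Call a particle path *good* if it lies outside $Z(t)$. Wall points are good paths.

### Step 1. The density along paths

Jensen's inequality gives $\bar P\ge a$. Moreover,

$$\frac d{dt}\int P=-(\gamma-1)\Big(\mathcal A(w)+\frac1\nu\int PF\Big)\le\frac{C\Lambda}\nu ,$$

so $\bar P\le P(M)+C\nu^{-1/3}$.

For large $\nu$, the quantity $\bar P-P-h$ is therefore negative where $\rho\ge\frac54M$ and positive where $\rho\le\frac12$. Since $\nu^{-1}\int_0^T\|F\|_\infty\,dt\le C\nu^{-1/3}$, equation (2.1) gives

$$\rho\le\tfrac32M\ \text{ everywhere},\qquad\rho\ge\frac1{4M}\ \text{ on good paths}. \tag{5.5}$$

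Let $z$ be $|\log\rho|$ on a good path, or $(\log\rho)_+$ on any path. We have $|\bar P-a|\le CS\le Ce^{-\kappa\tau}$. So (2.1) and (5.1) give

$$\nu z'\le-2\kappa z+C\big(e^{-\kappa\tau}+\nu^{-1/8}\phi+\Lambda\big).$$

By (5.4),

$$z\le C\big(e^{-\kappa\tau}+\nu^{-1/8}\phi\big). \tag{5.6}$$

Define $g_2=-(a-P)_+\mathbf 1_{Z(t)}$ and $g_1=g-g_2$. Then $g_1-(a-\bar P+h)$ equals $P-a$ outside $Z(t)$ and $(P-a)_+$ on $Z(t)$. Hence

$$\|g_1\|_\infty\le C\big(e^{-\kappa\tau}+\nu^{-1/8}\phi\big),\qquad-a\le g_2\le0,\qquad\|g_2\|_4\le CS^{1/2}\le Ce^{-b\tau/4}. \tag{5.7}$$

### Step 2. The vacuum stays away from the wall

Let $\delta(t)=\min\{d_0,\operatorname{dist}(Z(t),\partial\Omega)\}$, with $\delta=d_0$ if $Z$ is empty. This function is positive and Lipschitz. By (H),

$$\delta(0)\ge\min\{d_0,(2MK)^{-1/\alpha}\}\ge e^{-C\nu^{2/3}}.$$

At almost every time, either $\delta'=0$, or $\delta'=u(x)\cdot\nabla d(x)$ at a point $x\in Z(t)$ nearest to the wall. Apply Lemma 5 at that point. By (2.3) and (5.7),

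$$(\log\delta)'\ge-\frac1\nu\min\Big\{\frac{5a}{12},\ C\delta^{-1/2}e^{-b\tau/4}\Big\}-C\big(\Lambda+\nu^{-1}e^{-\kappa\tau}+\nu^{-9/8}\phi\big). \tag{5.8}$$

The last term has time integral at most $C(\nu^{2/3}+\nu^{5/8})$. Using the first entry of the minimum, we get

$$\delta\ge\exp\big(-C\nu^{2/3}-\tfrac{5a}{12}\tau\big).$$

Since $\frac b4-\frac{5a}{24}=\frac a{60}$, the minimum in (5.8) is then at most

$$C\min\big\{1,\exp(C\nu^{2/3}-a\tau/60)\big\}.$$

The integral of this expression in $\tau$ is at most $C\nu^{2/3}$. Integrating (5.8) again gives

$$\delta(t)\ge e^{-C\nu^{2/3}}\qquad(0\le t\le T). \tag{5.9}$$

### Step 3. The size of the oscillation at the wall

For $y\in\partial\Omega$ and $r\le\delta$, the function $g_2$ vanishes on $\Omega_r(y)$. So for every $r$, by (5.7) and (5.9),

$$r^{-1/2}\|g_2\|_{L^4(\Omega_r(y))}\le C\min\big\{1,e^{C\nu^{2/3}-b\tau/4}\big\}\le C\phi .$$

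The last inequality holds because $C\nu^{2/3}\le\kappa N$ for large $\nu$. Also $g_2(y)=0$ and $\|g_1\|_\infty+\|g_2\|_4\le C\phi$. Therefore

$$m_g(r)\le C\phi\min\{1,r^{-1/2}\}. \tag{5.10}$$

### Step 4. Hölder continuity at the wall

Define

$$Y(t)=\sup\Big\{\frac{|\rho(t,x)-\rho(t,y)|}{|x-y|^\alpha}:\ x\in\overline\Omega\setminus Z(t),\ y\in\partial\Omega,\ x\ne y\Big\}.$$

This is bounded on $[0,T]$, because $\alpha\le1-2/q$.

The set $Z(t)$ contributes to $m_Q(r)$ only when $r>\delta$. By (4.1) and (5.6), $\|P-a\|_4+|P(y)-a|\le C\phi$ for $y\in\partial\Omega$. Thus (3.4) and (5.9) give

$$\nu[h]_\alpha+\langle g\rangle\le C\langle Q\rangle\le CY+e^{C\nu^{2/3}}\phi. \tag{5.11}$$

Next we control how fast a path $X$ can approach a wall point. We have $\|g\|_\infty\le C$. Use the last assertion of Lemma 5 where $d\le d_0$, and $\|w\|_\infty\le C/\nu$ elsewhere. Together with (2.3) and (5.3), this gives

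$$\Big|\frac d{dt}d(X)\Big|\le\beta\,d(X),\qquad\beta=C\Lambda+C\nu^{-1}\min\{1,\nu^{7/8}\phi\}.$$

Put $G(t)=\exp\int_0^t\beta$. Then $1\le G\le e^{CN}$. For $s\le s'\le t$ we have $d(X(s'))\le d(X(t))\,G(t)/G(s)$.

Now integrate the bound for $|u|$ in (5.3) over $[s,t]$. Since $\int_0^T(\Lambda+\nu^{-1/8}\phi)\,dt\le C\nu^2$ and $d(X(t))\le|X(t)-y|$, we obtain

$$|X(s)-y|\le C\nu^2\,\frac{G(t)}{G(s)}\,|X(t)-y|\qquad(s\le t,\ y\in\partial\Omega). \tag{5.12}$$

For a good path $X$, let $z(s)=|\log\rho(s,X(s))-\log\rho(s,y)|$. Subtract (2.1) along $X$ and at $y$. By (5.1) and (5.5),

$$\nu z'\le-2\kappa z+([h]_\alpha+C\Lambda)\,|X(s)-y|^\alpha,\qquad z(0)\le CK|X(0)-y|^\alpha .$$

Integrate this inequality, and use (5.11), (5.12) and $2\alpha\le1/9$. The result is

$$\frac{Y(t)}{G(t)}\le C\nu^{1/9}\Big[Ke^{-2\kappa\tau}+\frac1\nu\int_0^te^{-2\kappa(t-s)/\nu}\Big(\Lambda+\frac{Y}{\nu G}+e^{C\nu^{2/3}}\phi\Big)ds\Big].$$

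By (5.4), the finite number $Y_*=\sup_{[0,T]}Y/(G\phi)$ satisfies

$$Y_*\le e^{C\nu^{2/3}}+C\nu^{-8/9}Y_* .$$

Absorbing the last term gives $Y\le e^{CN}\phi$. By (5.11), $\langle g\rangle\le e^{CN}\phi$.

### Step 5. Conclusion

Combining the last bound with (5.10) and (3.2), we find

$$\mathcal D(g)\le CN\phi=C\nu^{3/4}\phi\le\tfrac12\nu^{7/8}\phi$$

for large $\nu$. Together with (5.5), this strictly improves (5.2). So (5.2) holds throughout the lifespan, and by (F1) the solution is global. The bounds (1.2) follow from (4.1) and (4.2). ∎

## 6. Rough data and the incompressible limit

**End of the proof of Theorem 1.** Extend $\rho_0$ to a neighbourhood of $\overline\Omega$, constantly along outer normals, and mollify it at scale $\epsilon$.

The mollified function satisfies the Hölder condition in (H) with constant $CK$. For $|x-y|\ge\epsilon$, this follows by comparing both values with $\rho_0(y)$. For $|x-y|<\epsilon$, it follows because the gradient is $O(K\epsilon^{\alpha-1})$ within distance $\epsilon$ of $y$.

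Add $\epsilon$, normalize the mean, and approximate $u_0$ in $H^1_0$ by smooth compactly supported fields. These data are regular. For small $\epsilon$ they satisfy (H) with constants $\frac43M$ and $CK$.

By Section 5, the corresponding solutions are global and satisfy (1.2) uniformly in $\epsilon$. In particular, (5.5) gives $\rho\le\frac32\cdot\frac43M=2M$. Now apply (F5) and lower semicontinuity. ∎

**Proof of Corollary 2.** The energy inequality bounds $u^\nu$ in $L^2_tH^1_0$ and gives $\|\operatorname{div}u^\nu\|_{L^2_{t,x}}\le C\nu^{-1/2}$. Along a subsequence, $u^\nu\rightharpoonup U$ in $L^2_tH^1_0$ and $\rho^\nu\to\varrho$ in $C([0,T];H^{-1})$. So $\operatorname{div}U=0$, and $\varrho$ solves the continuity equation with velocity $U$.

By renormalization [9], $\|\varrho(t)\|_2=\|\rho_0\|_2$, and

$$\|\rho^\nu(t)\|_2^2-\|\rho^\nu_0\|_2^2=-\int_0^t\!\!\int(\rho^\nu)^2\operatorname{div}u^\nu\to0 .$$

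Hence $\rho^\nu(t)\to\varrho(t)$ strongly in $L^2$, and $\sqrt{\rho^\nu}u^\nu\rightharpoonup\sqrt\varrho\,U$.

Let $V$ be the space of solenoidal fields in $H_0^1$. The momenta $\rho^\nu u^\nu$ are bounded in $L^\infty_tL^2$, and their time derivatives are bounded in $L^2_t(V\cap H^2)'$. By the Aubin–Lions lemma they converge to $\varrho U$ in $L^2(0,T;V')$.

By (F2), $u^\nu$ differs from an element of $L^2_tV$ by $O(\nu^{-1/2})$ in $L^2_tH_0^1$. Therefore $\iint\rho^\nu|u^\nu|^2\to\iint\varrho|U|^2$. This gives the strong convergence of $\sqrt{\rho^\nu}u^\nu$, and we can pass to the limit in the momentum equation against solenoidal test fields. ∎

## 7. Proof of Theorem 3

Constants may now depend on $\Omega,\nu,a,\gamma,\varepsilon,R$. We identify $\mathbb R^2$ with $\mathbb C$ and write $\theta=\arg x$.

Choose smooth functions $0\le\chi_n\le1$ that equal $1$ on $[e^{-2n},\frac12]$ and vanish near $0$ and on $[1,\infty)$. Set

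$$\rho_0^n=c_n\big(1+\varepsilon\chi_n(|x|)\sin^2\theta\big)^{1/\gamma},\qquad u_0^n=0,$$

where $c_n\in[(1+\varepsilon)^{-1},1]$ normalizes the mean. Then $\|\rho_0^n-1\|_\infty\le\varepsilon$.

Suppose the conclusion fails for every $n$. By (F1), all these solutions exist on $[0,T_0]$ with $\rho\le R$. By uniqueness they are symmetric under $x_1\mapsto-x_1$.

The estimates (2.2), (2.3), (4.3), (4.5) and (4.6) hold for our fixed $\nu$, with constants independent of $n$. Also $A(0)^2+\int_0^{T_0}A^2\,dt\le C$. Gronwall's inequality then bounds $\sup A$, $\int B^2$ and $\int\sigma\|\nabla\dot u\|_2^2$. So (4.6) gives

$$\int_0^t\Lambda\le Ct^{4/9}\qquad\text{uniformly in }n. \tag{7.1}$$

### Step 1. The structure of $w$ at a fixed time

Let $\omega=\operatorname{curl}w$. The equation $Lw=\nabla Q$ says that $\nabla h+\nabla^\perp\omega=0$. So $\Phi=h+i\omega$ is holomorphic. By symmetry, $h_r:=\Phi(ir)$ is real. We claim that for $0<r\le1$,

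$$|h_r|\le C(1+|\log r|),\qquad|\Phi(z)-h_r|\le C\ell_r(z),\qquad\ell_r(z):=\log\frac{(|z|+r)^2}{r\,d(z)}, \tag{7.2}$$

$$w(x)=\nu^{-1}h_r\,x_2e_2+O(r)\qquad(|x|=r), \tag{7.3}$$

$$\frac{\pi(1+\nu)}2\,h_r=\int_r^1\!\!\int_0^\pi P(se^{i\theta})\cos2\theta\,d\theta\,\frac{ds}s+O(1). \tag{7.4}$$

*Proof of (7.2).* Decompose $Q=\sum Q_j$ on the annuli used in Lemma 4, and solve $Lw_j=\nabla Q_j$ in $H^1_0$. Then $\|\nabla w_j\|_2\le Cr_j$, and $\operatorname{curl}w_j$ is harmonic. As in that lemma,

$$|\Phi'|=|\nabla\omega|\le C\sum_j r_j^{-1}\le C/d .$$

Since $\|\Phi\|_2\le C$, it follows that $|\Phi|\le C(1+|\log d|)$. This proves the first bound, and the second for $|z|\ge1$. For $|z|<1$, join $z$ to $ir$ by two vertical segments and a horizontal segment at height $|z|+r$, and integrate $\Phi'$.

*Proof of (7.3).* Let $\zeta$ be a cutoff that equals $1$ on $\{|z|\le2\}$ and is supported in $\{|z|<4\}$. Extend $U=w-\nu^{-1}h_r\zeta z_2e_2$ by zero outside $\Omega$. By (7.2), $|\operatorname{div}U|+|\operatorname{curl}U|\le C\ell_r$. Since $U(0)=U(-x)=0$, the Biot–Savart formula gives

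$$|U(x)|=|U(x)-2U(0)+U(-x)|\le C\int_\Omega\frac{r^2\,\ell_r(z)}{|z|\,|z-x|\,|z+x|}\,dz\le Cr .$$

For the last inequality, rescale by $r$ on $\{|z|<4\}$, where $d(z)=z_2$. The rest of the integral is $O(r^2(1+|\log r|))$.

*Proof of (7.4).* Let $f=2\partial_z(w_1+iw_2)=\operatorname{div}w+i\omega$, and let $\Gamma=\{r<|z|<1,\ z_2>0\}$. Green's formula and (7.3) give

$$\int_\Gamma\frac{\nu f}{\bar z^2}=-\frac\nu r\int_0^\pi(w_1+iw_2)(re^{i\theta})\,e^{i\theta}\,d\theta+O(1)=\frac\pi2h_r+O(1).$$

Here and below, a bar denotes complex conjugation. Since $\partial_\theta\Phi=is\,\partial_s\Phi$, integration by parts in $\theta$ gives

$$\int_0^\pi\Phi e^{\pm2i\theta}\,d\theta=\mp\frac s2\,\partial_s\int_0^\pi\Phi\,(e^{\pm2i\theta}-1)\,d\theta .$$

Integrate against $ds/s$ and use (7.2). We obtain

$$\int_\Gamma\frac{\Phi}{\bar z^{2}}=-\frac\pi2h_r+O(1),\qquad\int_\Gamma\frac{\bar\Phi}{\bar z^{2}}=\frac\pi2h_r+O(1).$$

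Now insert $\nu f=Q+\frac{1+\nu}2\Phi+\frac{1-\nu}2\bar\Phi$ and take real parts. Since $\int_0^\pi\cos2\theta\,d\theta=0$, we may replace $Q$ by $P$. This proves (7.4).

### Step 2. The flow for times of order $1/n$

Fix $k\ge1$. Below, $o(1)$ refers to $n\to\infty$ with $k$ fixed, uniformly for $t\le k/n$ and $s\in[e^{-n},1/n]$. Put

$$J_s(t)=\exp\Big(\frac1\nu\int_0^th_s\,dt'\Big)\in[e^{-Ck},e^{Ck}].$$

Let $X$ be the path with $X(t)=x=se^{i\theta}$. As long as $e^{-2n}\le|X|\le1$, (7.2) and (7.3) give $|(\log|X|)'|\le C(n+\Lambda)$. Hence, for large $n$, we have $C_k^{-1}\le|X|/s\le C_k$ on $[0,t]$. Using (7.2) and (7.3) again,

$$X'=\nu^{-1}h_sX_2e_2+O_k\big((1+\Lambda)s\big).$$

By (7.1), for $t'\le t$,

$$X(t')=\Big(x_1,\ x_2\frac{J_s(t')}{J_s(t)}\Big)+o(1)\,s .$$

Suppose $\theta$ lies in a fixed compact subset of $(0,\pi)$. Then $X_2$ is comparable to $s$, so $h(X)-h_s$ is bounded independently of $n$. Write $J=J_s(t)$. Equation (2.1) gives $\rho(t,x)=(1+o(1))\rho_0^n(X(0))/J$. That is,

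$$P(t,se^{i\theta})=ac_n^\gamma J^{-\gamma}\big(1+\varepsilon q_J(\theta)\big)+o(1),\qquad q_J(\theta)=\frac{\sin^2\theta}{\sin^2\theta+J^2\cos^2\theta}.$$

Since $\rho\le R$ and $c_n\ge2/3$, it follows that for large $n$,

$$J_s(t)\ge\frac1{2R}. \tag{7.5}$$

The pressure is bounded, so angles near $0$ and $\pi$ contribute arbitrarily little to the angular integral. Therefore

$$\int_0^\pi P\cos2\theta\,d\theta=-a\varepsilon c_n^\gamma J^{-\gamma}I(J)+o(1),\qquad I(J)=-\int_0^\pi q_J\cos2\theta\,d\theta. \tag{7.6}$$

The function $I$ is continuous. It is positive, because $q_J$ is a strictly decreasing function of $\cos2\theta$ and $\cos2\theta$ has mean zero.

### Step 3. The contradiction

In (7.4), the range $s\ge1/n$ contributes $O(\log n)$. By the sign in (7.6), we get $h_r\le o(1)\,n$ for all $r\in[e^{-n},1/n]$. Hence $J_r(t)\le2$ for large $n$.

Together with (7.5), this places $J$ in the interval $[1/(2R),2]$, which does not depend on $k$. So (7.4) and (7.6) give a constant $c>0$, independent of $k$, such that for large $n$,

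$$h_{e^{-n}}(t)\le-cn\qquad(0\le t\le k/n).$$

Thus $J_{e^{-n}}(k/n)\le e^{-ck/\nu}$. For large $k$ this contradicts (7.5). ∎
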